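\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{deff}{Definition}
\newtheorem{remk}{Remark}

\begin{document}

\title[On computing Sylow subgroups and exponents]{On computing Sylow subgroups and exponents \\ of permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

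\begin{abstract}
Let $G$ be a permutation group of degree $n$, given by generators, and let $p$ be a prime. We give deterministic polynomial-time algorithms that find a Sylow $p$-subgroup of $G$, compute its normalizer, and conjugate one Sylow $p$-subgroup to another, without using the classification of finite simple groups. Kantor's algorithms for these problems depend on the classification, even for finding a single element of order $p$. Our starting point is an algorithm that lists, up to conjugacy, all the cycles of elements of $G$. It also shows that the exponent of $G$ can be computed in polynomial time. The underlying count gives an elementary proof of the Isaacs--Kantor--Spaltenstein bound on the proportion of $p$-singular elements, and extends it from primes to prime powers.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $\Omega$ be a set of size $n$ and let $G \leqs \Sym(\Omega)$ be a group given by a list of generators. Although $|G|$ can be exponential in $n$, the methods of Sims \cite{Sims} allow one to compute the order of $G$, test membership and find point stabilizers in polynomial time \cite{FHL}. Finding Sylow subgroups has proved to be much harder. In a series of papers, Kantor obtained polynomial-time versions of Cauchy's theorem \cite{K1} and of Sylow's theorems \cite{K2}, and a polynomial-time algorithm for Sylow normalizers \cite{K3}. These algorithms reduce to the case of a simple group, identify it by means of the classification of finite simple groups, and then work in its natural geometry. The classification is also used in the parallel algorithms of Kantor, Luks and Mark \cite{KLM}.

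This dependence is inherited by many later results, from the algorithms of Kantor and Luks for quotient groups \cite{KL} to the Sylow operations in recent work on graph isomorphism \cite[Lemma A.1]{GI}. It has been a long-standing problem to remove it, even for the task of finding one element of order $p$; see \cite{K4, KL, Lu} for discussion of the role of the classification in this subject. Elementary algorithms are known for restricted classes, such as solvable groups and groups whose nonabelian composition factors have bounded order (see Kantor and Taylor \cite{KT}).

Here we solve the problem for arbitrary permutation groups. All our algorithms are deterministic, and \emph{polynomial time} means time bounded by a polynomial in $n$ and the number of input generators. The polynomial does not depend on $p$. No result in this paper uses the classification.

\begin{thmA}
There are polynomial-time algorithms which, given $G \leqs \Sym(\Omega)$ and a prime $p$, carry out the following tasks.
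\begin{itemize}
\item[{\rm (i)}] Find a Sylow $p$-subgroup of $G$.
\item[{\rm (ii)}] Given two Sylow $p$-subgroups of $G$, find an element of $G$ conjugating one to the other.
\item[{\rm (iii)}] Given a Sylow $p$-subgroup $P$ of $G$, find $\bN_G(P)$.
\item[{\rm (iv)}] Given a $p$-element $x \in G$, find a Sylow $p$-subgroup of $G$ containing $x$.
\end{itemize}
\end{thmA}

Combining Theorem A with arguments of Kantor and Luks \cite{KL}, we also remove the classification from the following results of theirs.

\begin{thmB}
Let $G, H \leqs \Sym(\Omega)$ and let $K$ be a normal subgroup of $G$. The following can be found in polynomial time:
\begin{itemize}
\item[{\rm (i)}] the largest normal subgroup of $G$ contained in $H$;
\item[{\rm (ii)}] the preimages in $G$ of the centre and the Fitting subgroup of $G/K$.
\end{itemize}
\end{thmB}

The proof of Theorem A begins with a study of individual cycles.

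\begin{deff}
Let $g \in G$ and $\alpha \in \Omega$, and let $k$ be the length of the cycle of $g$ containing $\alpha$ (we allow $k=1$). The tuple
\[
z(g,\alpha) = (\alpha, \alpha^g, \ldots, \alpha^{g^{k-1}})
\]
is a \emph{pointed cycle} of $G$ of length $k$. We write $\cZ(G)$ for the set of pointed cycles. The group $G$ acts coordinatewise on $\cZ(G)$, with $z(g,\alpha)^h = z(g^h,\alpha^h)$.
\end{deff}

By a lemma of Parker (see Lemma \ref{l:parker}), $G$ has exactly $n$ orbits on $\cZ(G)$. We show that they can be found efficiently.

\begin{thmC}
Given $G \leqs \Sym(\Omega)$, one can find in polynomial time pairs $(g_i,\alpha_i)$, for $1 \leqs i \leqs n$, such that the $z(g_i,\alpha_i)$ represent all the $G$-orbits on $\cZ(G)$. In particular, one can find in polynomial time the set of cycle lengths occurring in $G$, the exponent of $G$, and an element of order $q$ for each prime power $q$ dividing the exponent.
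\end{thmC}

We know of no earlier polynomial-time algorithm for the exponent of a permutation group, with or without the classification. There is also a probabilistic counterpart to Theorem C.

\begin{thmD}
Suppose that $G \leqs \Sym(\Omega)$ has an element of order $m>1$, and let $r$ be the number of distinct primes dividing $m$. Then
\[
\frac{|\{g \in G \,:\, \mbox{$m$ divides $o(g)$}\}|}{|G|} \geqs \frac{1}{n^r}.
\]
\end{thmD}

\begin{remk}
Kantor \cite{K2} can extend an arbitrary $p$-subgroup to a Sylow $p$-subgroup. We recover this only for cyclic subgroups, in Theorem A(iv). We have not tried to optimize any running times.
\end{remk}

\begin{remk}
The closest precedent for Theorem C is due to Muzychuk and Ponomarenko \cite{MP}, who use the classification to find the conjugacy classes of regular cyclic subgroups in polynomial time. This corresponds to the pointed cycles of length $n$. It is important that Theorem C concerns one cycle at a time: deciding whether $G$ has an element of a given cycle type is NP-complete, even for $2$-generated abelian groups \cite{LR}.
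\end{remk}

\begin{remk}
For $m$ prime, the bound in Theorem D is a theorem of Isaacs, Kantor and Spaltenstein \cite{IKS}. Their proof uses the classification, and they also determine the cases of equality. Theorem D follows quickly from Parker's lemma, but we have not seen this deduction recorded. It is sharp for every prime power $m$, as one sees by taking $G = S_m$.
\end{remk}

\section{Some preliminary results}\label{s:prel}

Permutations act on the right and $x^g = g^{-1}xg$. For a tuple $z$ of points, $G_z$ is the subgroup fixing every entry of $z$. We write $|G|_p$ for the order of a Sylow $p$-subgroup of $G$. To \emph{find} a group means to find generators for it. Since there is nothing to prove if $p>n$, we assume that $p \leqs n$.

The following routines are standard consequences of \cite{FHL, Sims}; see also \cite{Lu} and \cite[Section 3.1]{Se}. They are the only algorithms that we quote in the proofs of Theorems A and C.

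\begin{lem}\label{l:tools}
Given $G \leqs \Sym(\Omega)$, the following can be done in time polynomial in the size of the input.
\begin{itemize}
\item[{\rm (i)}] Find the order and orbits of $G$, test membership in $G$, and find a generating set of size at most $n^2$.
\item[{\rm (ii)}] Given tuples $a$ and $b$ of points, find $G_a$, and either find $g \in G$ with $a^g = b$ or decide that there is none.
\item[{\rm (iii)}] Given an action of $G$ on another set, find its kernel, and find preimages of elements and subgroups of the induced group.
\item[{\rm (iv)}] Given $H \leqs G$ of index at most $n$, list coset representatives for $H$ in $G$, and hence find $\bN_G(H)$.
\item[{\rm (v)}] Given $T \leqs G$, find elements $t_i \in T$ and $g_i \in G$ such that the $t_i^{g_i}$ generate the normal closure of $T$ in $G$.
\end{itemize}
\end{lem}

We apply (i) to every group that we construct, so generating sets never grow beyond polynomial size.

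The next lemma is a special case of a standard fact about coprime action (see, for example, \cite[Lemma 2.5]{BGMN}).

\begin{lem}\label{l:coprime}
Let $K$ be a $p'$-subgroup of a finite group, normalized by an element $y$ of order $p$. If $x \in Ky$ has order $p$, then $x^k = y$ for some $k \in K$.
\end{lem}

\begin{proof}
Both $\langle x \rangle$ and $\langle y \rangle$ are Sylow $p$-subgroups of $K\langle y \rangle = \langle x \rangle K$. So $x^k \in \langle y \rangle$ for some $k \in K$, and then $x^k \in Ky \cap \langle y \rangle = \{y\}$.
\end{proof}

We will use the following result of Wielandt \cite{Wi} to represent certain quotient groups as permutation groups of small degree.

\begin{lem}\label{l:closure}
Let $D$ be a $p$-subgroup of $\Sym(\Omega)$. Then the group $W$ of all permutations of $\Omega$ that preserve every $D$-orbit on $\Omega \times \Omega$ is a $p$-group.
\end{lem}

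\begin{proof}
We use induction on $n$. Since $W$ preserves every $D$-orbit on $\Omega$, we may assume that $D$ is transitive and $n>1$. Let $D_0$ be a maximal subgroup of $D$ containing a point stabilizer. Then $D_0$ is normal of index $p$, and its orbits $B_i$ ($i \in \mathbb{Z}/p\mathbb{Z}$) can be labelled so that $D$ acts on the subscripts by translations. The relations $\bigcup_i B_i \times B_i$ and $\bigcup_i B_i \times B_{i+1}$ are $D$-invariant, so $W$ also permutes the $B_i$ by translations. Each $D_0$-orbit on $B_i \times B_i$ is the intersection of $B_i \times B_i$ with a $D$-orbit, so it is preserved by the kernel of the action of $W$ on $\{B_i\}$. By induction, this kernel induces a $p$-group on each $B_i$.
\end{proof}

Finally, we will build centralizers and normalizers by the usual Frattini argument.

\begin{lem}\label{l:gen}
Let a finite group $X$ act on a set and let $a$ be a point. Suppose that $U \subseteq X$ and that each point in the orbit of $a$ is mapped to $a$ by some element of $U$. Then $X = \langle X_a, U \rangle$.
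\end{lem}

\begin{proof}
If $g \in X$, then $gu \in X_a$ for some $u \in U$.
\end{proof}

\section{Proofs of Theorems C and D}\label{s:cd}

We begin with Parker's lemma (see \cite[Section 2.8]{Ca}), stated for pointed cycles.

\begin{lem}\label{l:parker}
For each $G$-orbit $\mathcal{O}$ on $\cZ(G)$, there are exactly $|G|$ pairs $(g,\alpha) \in G \times \Omega$ with $z(g,\alpha) \in \mathcal{O}$. In particular, $G$ has exactly $n$ orbits on $\cZ(G)$.
\end{lem}

\begin{proof}
Let $z = z(g,\alpha)$. Then $z(g',\alpha') = z$ if and only if $\alpha' = \alpha$ and $g' \in G_z g$. So each of the $|G:G_z|$ elements in the orbit of $z$ arises from $|G_z|$ pairs. There are $n|G|$ pairs in total.
\end{proof}

\begin{proof}[Proof of Theorem D]
Suppose that a permutation group of degree $d$ has a pointed cycle of length $k$. By Lemma \ref{l:parker}, the number of pairs $(g,\alpha)$ for which $z(g,\alpha)$ has length $k$ is at least the order of the group. Each $g$ occurs in at most $d$ pairs, so the proportion of elements having a cycle of length $k$ is at least $1/d$.

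Now let $x \in G$ have order $m = q_1 \cdots q_r$, where the $q_i$ are powers of distinct primes. For each $i$, there is a point $\alpha_i$ whose $x$-cycle has length divisible by $q_i$. In the faithful action of $G$ on $\Omega^r$, the $x$-cycle of $(\alpha_1, \ldots, \alpha_r)$ has length $m$. The result follows by taking $d = n^r$ and $k = m$.
\end{proof}

The idea behind Theorem C is to build pointed cycles one entry at a time. Parker's lemma guarantees that the search never has more than $n$ inequivalent branches.

\begin{proof}[Proof of Theorem C]
For $0 \leqs j \leqs n$, set
\[
T_j = \{(\alpha, \alpha^g, \ldots, \alpha^{g^j}) \,:\, g \in G,\ \alpha \in \Omega\},
\]
and call $g$ a \emph{witness} for the displayed tuple. Repeating a pointed cycle periodically and keeping the first $j+1$ entries defines a $G$-equivariant surjection $\cZ(G) \to T_j$, which is a bijection when $j=n$. By Lemma \ref{l:parker}, $G$ has at most $n$ orbits on each $T_j$.

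We find orbit representatives for $T_0, T_1, \ldots, T_n$ in turn, each with a witness. For $T_0$ we take representatives of the $G$-orbits on $\Omega$, with witness $1$. Suppose that $j<n$ and that $t = (\alpha_0, \ldots, \alpha_j)$ is one of our representatives for $T_j$, with witness $g$. Let $K$ be the pointwise stabilizer in $G$ of $\alpha_1, \ldots, \alpha_j$ (so $K=G$ if $j=0$). The witnesses for $t$ are precisely the elements of $gK$. Hence the members of $T_{j+1}$ that begin with $t$ are the tuples
\[
(\alpha_0, \ldots, \alpha_j, \beta), \qquad \beta \in (\alpha_j^g)^K.
\]
For each such $\beta$ we find $h \in K$ with $\alpha_j^{gh} = \beta$, and then $gh$ is a witness.

Every $G$-orbit on $T_{j+1}$ contains a tuple beginning with one of our representatives for $T_j$. So we have constructed at most $n^2$ tuples, and they meet every orbit. Using Lemma \ref{l:tools}(ii), we keep one tuple from each orbit, which leaves at most $n$. Each of the $n$ stages therefore takes polynomial time, and the last one gives the required pairs $(g_i,\alpha_i)$.

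The lengths of the $z(g_i,\alpha_i)$ are all the cycle lengths occurring in $G$, and the exponent of $G$ is their least common multiple. If a prime power $q$ divides the exponent, then it divides the length of some $z(g_i,\alpha_i)$, and $g_i^{o(g_i)/q}$ has order $q$.
\end{proof}

\begin{rem}
Let $m$ have $r \geqs 1$ distinct prime divisors. As in the proof of Theorem D, $G$ has an element of order $m$ if and only if it has a cycle on $\Omega^r$ of length divisible by $m$. So for fixed $r$, Theorem C finds an element of order $m$ in polynomial time whenever there is one.
\end{rem}

\section{Proof of Theorem A}\label{s:a}

We first handle groups in which some point stabilizer has order prime to $p$. In such a group, two elements of order $p$ that agree on a suitable cycle are conjugate, and a conjugating element can be built without backtracking.

\begin{prop}\label{p:cent}
Let $X \leqs \Sym(\Gamma)$ and suppose that $X_\gamma$ is a $p'$-group for a given point $\gamma \in \Gamma$. The following can be done in polynomial time.
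\begin{itemize}
\item[{\rm (i)}] Given $x,y \in X$ of order $p$, either find $g \in X$ with $x^g = y$ or decide that there is none.
\item[{\rm (ii)}] Given $y \in X$ of order $p$, find $\bC_X(y)$.
\item[{\rm (iii)}] If $p$ divides $|X|$, find $y \in X$ of order $p$ such that $|X:\bC_X(y)|$ is prime to $p$.
\end{itemize}
\end{prop}

\begin{proof}
Let $y \in X$ have order $p$ and let $C_1, \ldots, C_s$ be its cycles, including the fixed points, with $\gamma \in C_1$. Choose $\alpha_i \in C_i$ with $\alpha_1 = \gamma$. Set $A_i = C_1 \cup \cdots \cup C_i$ and let $X_i$ be the pointwise stabilizer of $A_i$ in $X$, with $X_0 = X$. Then $y$ normalizes each $X_i$, and $X_i$ is a $p'$-group for $i \geqs 1$. For any $x \in X$ of order $p$ we have:
\begin{itemize}
\item[{\rm (a)}] If $z(x,\beta)^g = z(y,\alpha_i)$, then $x^g$ agrees with $y$ on $C_i$.
\item[{\rm (b)}] If $x^g = y$, then $z(x,\beta)^g = z(y,\alpha_i)$, where $\beta = \alpha_i^{g^{-1}}$.
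\end{itemize}

\smallskip
\noindent \emph{Claim. If $i \geqs 1$ and $x \in X$ is an element of order $p$ that agrees with $y$ on $A_i$, then we can find $k \in X_i$ with $x^k = y$ in polynomial time.}
\smallskip

If $i=s$ then $x=y$, so assume $i<s$. We have $x \in X_iy$, so $x$ and $y$ are $X_i$-conjugate by Lemma \ref{l:coprime}. By (b), there exist $\beta \in \Gamma$ and $h \in X_i$ with $z(x,\beta)^h = z(y,\alpha_{i+1})$. We find such a pair by trying every $\beta$ and applying Lemma \ref{l:tools}(ii). Whichever pair we find, $x^h$ agrees with $y$ on $C_{i+1}$ by (a). It also agrees with $y$ on $A_i$, because $x$ preserves $A_i$ and $h$ fixes it pointwise. So we may replace $(x,i)$ by $(x^h,i+1)$ and repeat. This proves the claim.

For (i), we search for $\beta \in \Gamma$ and $g \in X$ with $z(x,\beta)^g = z(y,\gamma)$. If there are none, then $x$ and $y$ are not conjugate, by (b). Otherwise the claim applies to $x^g$ with $i=1$.

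For (ii), set $Y_i = \bC_{X_i}(y)$ and note that $Y_s = 1$. For $i \geqs 1$, the stabilizer of $\alpha_i$ in $Y_{i-1}$ is $Y_i$. For each $\beta \in \Gamma$, we look for $g \in X_{i-1}$ with $z(y,\beta)^g = z(y,\alpha_i)$. By (b), we succeed for every $\beta$ in the $Y_{i-1}$-orbit of $\alpha_i$. Whenever we succeed, $y^g$ agrees with $y$ on $A_i$, so the claim gives $k \in X_i$ with $y^{gk} = y$. Then $gk \in Y_{i-1}$ maps $\beta$ to $\alpha_i$. By Lemma \ref{l:gen}, these elements and $Y_i$ generate $Y_{i-1}$. Taking $i = s, s-1, \ldots, 1$, we obtain $Y_0 = \bC_X(y)$.

For (iii), apply Theorem C to $X$ and keep the pairs $(g,\alpha)$ for which $\alpha \in \gamma^X$ and $z(g,\alpha)$ has length $p$. Replace each such $g$ by $g^e$, where $e \equiv 1 \pmod p$ and $e$ is divisible by the $p'$-part of $o(g)$. This does not change $z(g,\alpha)$. Now $g^p$ is a $p$-element of the $p'$-group $X_\alpha$, so $g$ has order $p$.

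These elements meet every conjugacy class of elements of order $p$. Indeed, if $x \in X$ has order $p$, then $z(x,\gamma)$ has length $p$, so $z(x^h,\gamma^h) = z(g,\alpha)$ for some $h \in X$ and one of our pairs $(g,\alpha)$. Writing $z = z(g,\alpha)$, we have $x^h \in X_zg$, where $X_z$ is a $p'$-group normalized by $g$. So $x$ is conjugate to $g$ by Lemma \ref{l:coprime}. In particular, one of our elements is central in a Sylow $p$-subgroup of $X$, and we identify such an element using (ii).
\end{proof}

Next we prove the first three parts of Theorem A in a special case. We descend through centralizers of elements that are central in a Sylow subgroup, a strategy also used in the practical algorithm of Butler and Cannon \cite{BC}.

\begin{prop}\label{p:local}
Suppose we are given $L \leqs \Sym(\Omega)$, a point $\omega \in \Omega$, and a normal $p$-subgroup $D$ of $L$ that contains a Sylow $p$-subgroup of $L_\omega$. The following can be done in polynomial time.
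\begin{itemize}
\item[{\rm (i)}] Find a Sylow $p$-subgroup of $L$.
\item[{\rm (ii)}] Given Sylow $p$-subgroups $S$ and $R$ of $L$, find $g \in L$ with $R^g = S$.
\item[{\rm (iii)}] Given a Sylow $p$-subgroup $S$ of $L$, find $\bN_L(S)$.
\end{itemize}
\end{prop}

\begin{proof}
Since $|L:L_\omega| \leqs n$, we have
\begin{equation}\label{e:index}
|L|_p \leqs n|D|.
\end{equation}
Let $\Gamma$ be the set of $D$-orbits on $\Omega \times \Omega$, so $|\Gamma| \leqs n^2$. Let $K$ be the kernel of the action of $L$ on $\Gamma$ and set $X = L/K \leqs \Sym(\Gamma)$. We use bars for images in $X$. By Lemma \ref{l:closure}, $K$ is a $p$-group, and it contains $D$. Let $\gamma \in \Gamma$ be the orbit of $(\omega,\omega)$. Its stabilizer in $L$ is $L_\omega D$, so $X_\gamma$ is a $p'$-group and Proposition \ref{p:cent} applies to $X$.

If $p$ does not divide $|X|$, then $K$ is the unique Sylow $p$-subgroup of $L$ and all three tasks are trivial. So assume that $p$ divides $|X|$. If $y \in X$ has order $p$ and $|X:\bC_X(y)|$ is prime to $p$, let $L(y)$ and $D(y)$ be the preimages in $L$ of $\bC_X(y)$ and $\langle y \rangle$. We can find these groups by Proposition \ref{p:cent}(ii). They are subgroups of $\Sym(\Omega)$ satisfying the hypothesis of the proposition with the same point $\omega$, and
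\begin{equation}\label{e:progress}
|L(y)|_p = |L|_p, \qquad |D(y)| \geqs p|D|.
\end{equation}

For (i), we find such an element $y$ by Proposition \ref{p:cent}(iii) and apply (i) recursively to $(L(y),D(y))$.

For (ii), note that $\bar{S}$ and $\bar{R}$ have order at most $n$ by \eqref{e:index}, so we can list their elements. Choose $y \in \bZ(\bar{S})$ of order $p$. By Sylow's theorem, some $x \in \bZ(\bar{R})$ is conjugate to $y$ in $X$. Using Proposition \ref{p:cent}(i), we find such an $x$, together with $g \in L$ such that $x^{\bar{g}} = y$. Then $R^g$ and $S$ are Sylow $p$-subgroups of $L(y)$, and we apply (ii) recursively to $(L(y),D(y))$.

For (iii), choose $y$ in the same way. The group $\bN_L(S)$ acts on $\bZ(\bar{S})$ and the stabilizer of $y$ is $\bN_{L(y)}(S)$, which we find recursively. For each $x \in \bZ(\bar{S})$ that is conjugate to $y$ in $X$, we find $g \in L$ with $x^{\bar{g}} = y$. Then $S^g \leqs L(y)$, so (ii) gives $h \in L(y)$ with $S^{gh} = S$. The element $gh$ lies in $\bN_L(S)$ and maps $x$ to $y$. By Lemma \ref{l:gen}, these elements and $\bN_{L(y)}(S)$ generate $\bN_L(S)$.

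Each of the three procedures calls itself once, on subgroups of the original group $\Sym(\Omega)$. By \eqref{e:index} and \eqref{e:progress}, the depth of recursion is at most $\log_p n$. In addition, (iii) calls (ii) at most $n$ times at each depth. So all three run in polynomial time.
\end{proof}

We now turn to an arbitrary group $G \leqs \Sym(\Omega)$. The aim is to pass from a point stabilizer to $G$. Fix $\omega \in \Omega$, set $H = G_\omega$ and let $Q$ be a Sylow $p$-subgroup of $H$.

\begin{deff}
A \emph{tower} for $(G,\omega,Q)$ is a chain of $p$-subgroups
\[
Q = D_0 < D_1 < \cdots < D_t,
\]
together with the normalizers $N_j = \bN_G(D_j)$, such that $D_{j+1}$ is a Sylow $p$-subgroup of $N_j$ for $j<t$, and $D_t$ is a Sylow $p$-subgroup of $N_t$.
\end{deff}

A $p$-subgroup that is Sylow in its normalizer is Sylow in $G$, so $D_t$ is a Sylow $p$-subgroup of $G$. Since $|G|_p \leqs n|Q|$, we have $t \leqs \log_p n$. Moreover, $Q \leqs D_j$ is a Sylow $p$-subgroup of $(N_j)_\omega$, so \emph{Proposition \ref{p:local} applies to each pair $(N_j,D_j)$}.

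By an \emph{$H$-query} we mean a call to a procedure that takes a Sylow $p$-subgroup of $H$ and returns an element of $H$ conjugating it to $Q$. We must count these calls carefully. If conjugating Sylow subgroups of $G$ required even two $H$-queries, then the recursion along a stabilizer chain could take exponential time. The following notion allows us to manage with one.

Suppose that the terms $D_0, \ldots, D_j$ and $N_0, \ldots, N_{j-1}$ of a tower are known, and let $R$ be a subgroup of $G$ of order $|D_j|$. For $\beta \in \omega^G$, define
\[
R_0(\beta) = R_\beta, \qquad R_{i+1}(\beta) = \bN_R(R_i(\beta)).
\]
We say that $\beta$ is \emph{admissible} for $R$ if $|R_i(\beta)| = |D_i|$ for $0 \leqs i \leqs j$. In this case $R_j(\beta) = R$. Every $R_i(\beta)$ has index at most $n$ in $R$, so Lemma \ref{l:tools}(iv) allows us to test admissibility in polynomial time, with no $H$-queries.

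\begin{lem}\label{l:adm}
With the above notation, the following hold.
\begin{itemize}
\item[{\rm (i)}] If $R = D_j^g$ with $g \in G$, then $R_i(\omega^g) = D_i^g$ for $0 \leqs i \leqs j$. In particular, $\omega^g$ is admissible for $R$.
\item[{\rm (ii)}] Let $\beta$ be admissible for $R$. In polynomial time, and with one $H$-query, we can find $x \in G$ such that $R^x = D_j$ and
\[
\beta^x = \omega \ \mbox{ if $j=0$}, \qquad R_{j-1}(\beta)^x = D_{j-1} \ \mbox{ if $j \geqs 1$}.
\]
\end{itemize}
\end{lem}

\begin{proof}
In (i) we may assume that $g=1$. Then $R_\omega$ is a $p$-subgroup of $H$ containing $Q$, so $R_\omega = D_0$. For $i<j$, the group $\bN_R(D_i)$ is a $p$-subgroup of $N_i$ containing $D_{i+1}$, so it equals $D_{i+1}$.

For (ii), write $R_i = R_i(\beta)$. We construct $x_0, \ldots, x_j \in G$ with $R_i^{x_i} = D_i$. First find $u \in G$ with $\beta^u = \omega$. Then $R_0^u$ is a subgroup of $H$ of order $|Q|$, so one $H$-query gives $h \in H$ with $R_0^{uh} = Q$. Set $x_0 = uh$ and note that $\beta^{x_0} = \omega$.

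Suppose that $i<j$ and $x_i$ has been found. The group $R_{i+1}^{x_i}$ normalizes $D_i$ and has order $|D_{i+1}|$, so it is a Sylow $p$-subgroup of $N_i$. By Proposition \ref{p:local}(ii), we can find $y \in N_i$ conjugating it to $D_{i+1}$. Then $x_{i+1} = x_iy$ conjugates $R_{i+1}$ to $D_{i+1}$, and it still conjugates $R_i$ to $D_i$. So $x = x_j$ has the required properties.
\end{proof}

\begin{ex}
The choice of $\beta$ matters. Let $p=2$ and let $G = {\rm PSL}_2(7)$ act on the cosets of a subgroup $Q$ of order $2$. Here $t=1$ and $D_1 = N_0$ is dihedral of order $8$. If $R$ is a Sylow $2$-subgroup, then each of its five involutions generates $R_\beta$ for some $\beta$. However, only the points fixed by the central involution of $R$ are admissible.
\end{ex}

\begin{prop}\label{p:tower}
Suppose that $Q$ and $\bN_H(Q)$ are known.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] A tower for $(G,\omega,Q)$ can be found in polynomial time, with at most $n(1+\log_2 n)$ $H$-queries.
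\item[{\rm (ii)}] Given this tower and a Sylow $p$-subgroup $R$ of $G$, we can find $x \in G$ with $R^x = D_t$ in polynomial time, with one $H$-query.
\end{itemize}
\end{prop}

\begin{proof}
For (i), suppose that $D_0, \ldots, D_j$ and $N_0, \ldots, N_{j-1}$ are known. We show how to find $N_j$. Take $R = D_j$, and for each admissible point $\beta$ let $x_\beta$ be the element given by Lemma \ref{l:adm}(ii). Then $x_\beta \in N_j$, and finding all of these elements takes at most $n$ $H$-queries. Set
\[
M = \left\{\begin{array}{ll}
\bN_H(Q) & \mbox{if $j=0$,} \\
\bN_{N_{j-1}}(D_j) & \mbox{if $j \geqs 1$.}
\end{array}\right.
\]
Then $M \leqs N_j$. The group $M$ is known if $j=0$, and otherwise we find it by Proposition \ref{p:local}(iii).

Let $g \in N_j$ and set $\beta = \omega^g$, which is admissible by Lemma \ref{l:adm}(i). If $j=0$, then $gx_\beta$ fixes $\omega$. If $j \geqs 1$, then $R_{j-1}(\beta) = D_{j-1}^g$, so $gx_\beta$ normalizes $D_{j-1}$. In both cases $gx_\beta \in M$. Therefore $N_j$ is generated by $M$ and the $x_\beta$.

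If $|N_j|_p = |D_j|$, then the tower is complete. Otherwise, we find a Sylow $p$-subgroup $D_{j+1}$ of $N_j$ by Proposition \ref{p:local}(i) and continue. There are at most $1+\log_2 n$ rounds.

For (ii), take $j=t$. By Sylow's theorem and Lemma \ref{l:adm}(i), some point is admissible for $R$. We find one by testing each point in turn, and then we apply Lemma \ref{l:adm}(ii) once.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem A]
Write $\Omega = \{\omega_1, \ldots, \omega_n\}$ and let $G^{(i)}$ be the pointwise stabilizer of $\omega_1, \ldots, \omega_i$, so that $G^{(0)} = G$ and $G^{(n)} = 1$. For $i = n, n-1, \ldots, 0$, we construct a Sylow $p$-subgroup $P_i$ of $G^{(i)}$, its normalizer in $G^{(i)}$, and a procedure $\mathcal{A}_i$ that conjugates any Sylow $p$-subgroup of $G^{(i)}$ to $P_i$.

This is trivial for $i=n$. To pass from $i$ to $i-1$, we use Proposition \ref{p:tower}(i) to find and store a tower for $(G^{(i-1)},\omega_i,P_i)$, answering the queries with $\mathcal{A}_i$. The top of this tower gives $P_{i-1}$ and its normalizer. We take $\mathcal{A}_{i-1}$ to be the procedure in Proposition \ref{p:tower}(ii), using the stored tower.

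There is a polynomial $f$, independent of $i$, such that one run of $\mathcal{A}_{i-1}$ consists of at most $f(n)$ steps and one run of $\mathcal{A}_i$. Hence each $\mathcal{A}_i$ takes time $O(nf(n))$. Building all $n$ towers requires at most $n^2(1+\log_2 n)$ runs of these procedures and polynomially many further steps. So in polynomial time we obtain $P = P_0$, $\bN_G(P)$ and $\mathcal{A}_0$. Parts (i), (ii) and (iii) follow.

For (iv), it suffices to conjugate $x$ into $P$. We maintain a subgroup $L$ of $G$ containing the current conjugate of $x$, and a Sylow $p$-subgroup $R$ of $L$ with $R \leqs P$. Initially $(L,R) = (G,P)$, and we stop when $L=R$.

Suppose that $L \ne R$. Then $L$ has an orbit $\Delta$ on which it does not induce a $p$-group. Choose $\alpha \in \Delta$ and set $z = z(x,\alpha)$. Since $x$ normalizes $L_z$, a Sylow $p$-subgroup of $\langle x \rangle L_z$ containing $x$ also contains a Sylow $p$-subgroup of $L_z$. Conjugating this group into $R$, we see that there is a tuple $w \in z^L \cap \cZ(R)$ such that $R_w$ is a Sylow $p$-subgroup of $L_w$. The set of such tuples is $R$-invariant. So by applying Theorem C to $R$ and testing the $n$ representatives, we find such a $w$, an element $y \in R$ having $w$ as a pointed cycle, and $g \in L$ with $z^g = w$.

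Now $x^g \in L_wy$, and $\langle y \rangle R_w$ is a Sylow $p$-subgroup of $\langle y \rangle L_w$. We replace $(x,L,R)$ by
\[
(x^g,\ \langle y \rangle L_w,\ \langle y \rangle R_w).
\]
The entries of $w$ lie in $\Delta$ and form an orbit of $\langle y \rangle L_w$, on which this group induces a cyclic $p$-group. By the choice of $\Delta$, the new group $L$ is a proper subgroup of the old one. So the process stops after at most $\log_2 |G| \leqs n\log_2 n$ rounds.
\end{proof}

\section{Proof of Theorem B}\label{s:b}

The arguments in this section are those of Kantor and Luks \cite{KL}, with Theorem A in place of Kantor's algorithms. We need one further result, due to Luks: if $T, H \leqs \Sym(\Omega)$ and $T$ is solvable, then $T \cap H$ can be found in polynomial time \cite[Corollary 6.4]{Lu}. Its proof does not use the classification, and we only apply it when $T$ is a $p$-group.

\begin{proof}[Proof of Theorem B]
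For (i), let $C$ be the largest normal subgroup of $G$ contained in $H$. Let $p$ be a prime dividing $|G|$ and let $P$ be a Sylow $p$-subgroup of $G$, found by Theorem A. Then $C \cap P$ is a Sylow $p$-subgroup of $C$, so it suffices to find $C \cap P$ for each $p$.

Start with $T = P$. If the normal closure of $T$ in $G$ is not contained in $H$, then Lemma \ref{l:tools}(v) gives $g \in G$ with $T^g \not\leqs H$. We replace $T$ by the proper subgroup $T \cap H^{g^{-1}}$, which still contains $C \cap P$. After at most $\log_2|P|$ steps, the normal closure of $T$ lies in $H$. Then $T \leqs C$ and thus $T = C \cap P$.

For (ii), let $G \times G$ act on two disjoint copies of $\Omega$ and set
\[
E = \{(g,gk) \,:\, g \in G,\ k \in K\}.
\]
Modulo $K \times K$, this is the diagonal subgroup of $G/K \times G/K$. The core of the diagonal consists of the pairs $(c,c)$ with $c \in \bZ(G/K)$. So the preimage of $\bZ(G/K)$ is the projection to the first factor of the core of $E$ in $G \times G$, which we find by (i). Similarly, the preimage of $\bO_p(G/K)$ is the core of $PK$ in $G$. As $p$ varies, these groups and $K$ generate the preimage of the Fitting subgroup.
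\end{proof}

We finish with two questions that our methods leave open. Is there an elementary polynomial-time algorithm that extends an arbitrary $p$-subgroup of $G$ to a Sylow $p$-subgroup? And given a normal subgroup $K$ of $G$, can the exponent of $G/K$ be computed in polynomial time?

\end{document}
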